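\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem*{organisation}{Organisation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Lieb--Thirring inequalities for complex potentials]{Lieb--Thirring inequalities for complex potentials and weighted oscillatory integral estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study scale-invariant bounds on the eigenvalue sums of $-\Delta+V$ for complex $V\in L^{\gamma+d/2}(\R^d)$. For $\gamma>\frac12$ and every $d\ge1$ we determine exactly which bounds hold, including all endpoints. The central estimate is
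\[
\sum_j \operatorname{dist}(E_j,[0,\infty))^{2\gamma}\le C\Big(\int|V|^{\gamma+d/2}\Big)^2 .
\]
It removes the loss in the exponent and the weights at high energy from a theorem of Frank. For $d\ge2$ and $\gamma\le\frac12$ we obtain the endpoint missing from a theorem of Frank and Sabin. The main tool is a truncation of the resolvent which depends on the potential. It is controlled by an oscillatory integral estimate with an imaginary power, which Bez, Lee and Nakamura used for Strichartz estimates.
\end{abstract}

\maketitle

\section{Introduction}

For a potential $V:\R^d\to\C$, let $E_j=E_j(V)$ be the eigenvalues of $-\Delta+V$ in $\Omega=\C\setminus[0,\infty)$, repeated according to algebraic multiplicity. Write $\delta(z)=\operatorname{dist}(z,[0,\infty))$. Our subject is the family of estimates
\begin{equation}\label{e:main}
\sum_j |E_j|^\alpha\bigg(\frac{\delta(E_j)}{|E_j|}\bigg)^{\beta}\lesssim M(V)^{\alpha/\gamma},\qquad M(V)=\int_{\R^d}|V|^{\gamma+d/2},
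\end{equation}
with a constant independent of $V$. The power on the right is dictated by the scaling $V\to\lambda^2V(\lambda\,\cdot)$, and the estimate becomes stronger as $\beta$ decreases.

Given $\gamma$, the problem is to find all pairs $(\alpha,\beta)$ for which \eqref{e:main} holds. Demuth, Hansmann and Katriel \cite{DHK2} asked about a special case, and the general family is discussed among the open problems of Cuenin and Frank \cite{CF}. The answer measures how quickly eigenvalues can accumulate on the essential spectrum.

\subsection{Classical eigenvalue bounds}
For real $V$ we have $\delta(E_j)=|E_j|$, and \eqref{e:main} with $\alpha=\gamma$ is the Lieb--Thirring inequality \cite{LT}. For complex $V$, Frank \cite{F1,F3} showed that every eigenvalue $E\in\Omega$ satisfies
\begin{align}
|E|^\gamma&\lesssim M(V) &&(d\ge2,\ 0<\gamma\le\tfrac12),\label{e:single1}\\
\delta(E)^{\gamma-1/2}|E|^{1/2}&\lesssim M(V)&&(d\ge1,\ \gamma\ge\tfrac12).\label{e:single2}
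\end{align}
B\"ogli and Cuenin \cite{BC} showed that \eqref{e:single1} is false for $\gamma>\frac12$.

\subsection{Eigenvalue sums for complex potentials -- known results}
We define the \emph{critical pair} by
\[
(\alpha_*,\beta_*)=\begin{cases}(2\gamma,2\gamma),&\gamma\ge\frac12,\\[2pt] \big(\frac{2\gamma(d-1)}{d-2\gamma},1\big),&\gamma\le\frac12,\ d\ge2.\end{cases}
\]
The following results were obtained after the work of Frank, Laptev, Lieb and Seiringer \cite{FLLS} on eigenvalues outside a cone.

\begin{theorem}\cite{DHK,BS,BPS,FS,F3}\label{t:known}
\begin{enumerate}
\item[$(i)$] If $\gamma\ge1$, then \eqref{e:main} holds for $\alpha=\gamma$ and $\beta>\gamma+\frac d2$.
\item[$(ii)$] If $\gamma>\frac12$, then \eqref{e:main} fails for $(\alpha,\beta)=(\gamma,\gamma+\frac d2)$.
\item[$(iii)$] If $d\ge2$ and $0<\gamma\le\frac12$, then \eqref{e:main} holds for $\beta=1$, provided $\alpha\ge\frac12$ and $\alpha>\alpha_*$.
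\item[$(iv)$] If $\gamma>\frac12$, then \eqref{e:main} holds for $\alpha=\beta>2\gamma$ when the sum is restricted to $|E_j|^\gamma\lesssim M(V)$.
\end{enumerate}
\end{theorem}

Part $(i)$ is due to Demuth--Hansmann--Katriel. Part $(ii)$ is due to B\"ogli--\v Stampach for $d=1$ and to B\"ogli--Petpradittha--\v Stampach for $d\ge2$, and it is the only part used in our proofs. Part $(iii)$ is due to Frank--Sabin. Part $(iv)$ is due to Frank, whose bound for the remaining eigenvalues carries an additional negative power of $|E_j|$. Neither $(iii)$ nor $(iv)$ reaches the critical pair.

\subsection{Main new results}
For $n\ge1$ we set
\[
L_n(\alpha)=n+\alpha\Big(1-\frac n{2\gamma}\Big).
\]
Our first result solves the problem for $\gamma>\frac12$.

\begin{theorem}[The case $\gamma>\frac12$]\label{t:large}
Let $d\ge1$ and $\gamma>\frac12$. Then \eqref{e:main} holds for all $V\in L^{\gamma+d/2}$ if and only if
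\[
\alpha\ge\gamma,\qquad \beta\ge\max\{L_1(\alpha),L_d(\alpha)\},\qquad(\alpha,\beta)\ne(\gamma,\gamma+\tfrac d2).
\]
In particular,
\begin{equation}\label{e:critical}
\sum_j\delta(E_j)^{2\gamma}\lesssim M(V)^2 .
\end{equation}
\end{theorem}

The boundary of this region consists of a vertical ray from $(\gamma,\gamma+\frac d2)$, a segment joining that point to $(2\gamma,2\gamma)$, and a ray from $(2\gamma,2\gamma)$. To our knowledge, the estimates on the closure of the segment (apart from the excluded point) and on the last ray are new.

\begin{theorem}[The case $\gamma\le\frac12$]\label{t:small}
Let $d\ge2$ and $\frac d{4d-2}<\gamma\le\frac12$. Suppose $\alpha>\frac12$ and $\beta\ge1$. Then \eqref{e:main} holds for all $V\in L^{\gamma+d/2}$ if and only if $\beta\ge L_d(\alpha)$. In particular it holds at the critical pair, and
\[
\sum_j\delta(E_j)\lesssim\Big(\int_{\R^d}|V|^{\frac{d+1}2}\Big)^2 .
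\]
\end{theorem}

\begin{remark}
The condition $\gamma>\frac d{4d-2}$ means $\alpha_*>\frac12$. For smaller $\gamma$, all pairs with $\alpha>\frac12$ and $\beta\ge1$ are already covered by Theorem \ref{t:known}$(iii)$. When $\gamma\le\frac12$, we do not decide the cases $\alpha\le\frac12$ or $\beta<1$.
\end{remark}

\subsection{Oscillatory integrals with imaginary powers}
Frank and Sabin \cite{FS} obtain Schatten bounds by pairing an operator norm estimate with a Hilbert--Schmidt estimate. Bez, Lee and Nakamura \cite{BLN} carried this scheme to a critical exponent at which a dyadic decomposition diverges logarithmically. They observed that an imaginary power $t^{i\kappa}$ restores boundedness at the price of a pole $1/\kappa$, and that the pole can be cancelled.

We apply this idea to the resolvent $i\int_0^\infty e^{it(z+\Delta)}\dd t$. At a pair of points $(x,x')$ we cut the integral at time $t\sim|V(x)V(x')|^{-1/2}$. After multiplication by $|V(x)V(x')|^{1/2}$, the short-time part is a superposition of the oscillatory integrals in \cite{BLN}. If the cutoff has mean zero, their pole disappears and this part has small norm. The long-time part is Hilbert--Schmidt, and its squared norm can be integrated over \emph{all} energies by Plancherel's theorem.

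Splitting an operator into a bounded part and a Hilbert--Schmidt part according to the size of the potential goes back to Cwikel \cite{Cw}; see also \cite{HKRV}. The use of perturbation determinants follows \cite{DHK,FS,F3}.

\begin{organisation}
Section \ref{s:prelim} relates eigenvalue sums to integrals of singular values. Section \ref{s:osc} contains the oscillatory integral estimates. We treat the critical pair in Section \ref{s:critical} and the other pairs in Section \ref{s:noncritical}. The necessary conditions are proved in Section \ref{s:nec}, and Section \ref{s:app} records two consequences.
\end{organisation}

\section{Notation and preliminaries}\label{s:prelim}

Throughout, $q=\gamma+\frac d2$, so that $q>\max\{1,\frac d2\}$ in both main theorems. Implicit constants depend only on $d,\gamma,\alpha,\beta$. We write $\mathrm dA$ for area measure on $\C$, and
\[
w_{\alpha,\beta}(z)=|z|^{\alpha-\beta}\delta(z)^\beta .
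\]

\subsection{Schatten spaces}
For a compact operator $K$, let $s_n(K)$ be its singular values and $\lambda_n(K)$ its eigenvalues. The Schatten spaces are denoted by $\mathcal C^p$. We use the following facts from \cite{Simon}:
\begin{gather*}
s_n(K+K')\le s_n(K)+\|K'\|,\qquad s_{2n-1}(KK')\le s_n(K)s_n(K'),\\
\sum_n\log_+|\lambda_n(K)|\le\sum_n\log_+s_n(K),\qquad
\|g(D)W\|_{\mathcal C^p}\le\|g\|_p\|W\|_p\quad(p\ge2).
\end{gather*}
The last two are the inequalities of Weyl and of Kato--Seiler--Simon.

\subsection{The Birman--Schwinger operator}
For $V\in L^q$, the operator $-\Delta+V$ is defined by its quadratic form. Set
\[
W=|V|^{1/2},\qquad R(z)=(-\Delta-z)^{-1},\qquad K_V(z)=(V/W)R(z)W .
\]
A direct computation gives
\begin{equation}\label{e:symbol}
\int_{\R^d}\big||\xi|^2-z\big|^{-s}\dd\xi\lesssim|z|^{d/2-1}\delta(z)^{1-s},\qquad s>\max\{1,\tfrac d2\}.
\end{equation}
Hence $K_V$ is analytic on $\Omega$ with values in $\mathcal C^q$. Moreover, $\|K_V(z)\|\to0$ as $z\to\infty$ in any sector $\eta\le\arg z\le2\pi-\eta$ with $\eta>0$.

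Fix an integer $m\ge q$. For $\zeta\in\C$ let
\[
D_\zeta(z)={\det}_m(1+\zeta K_V(z))=\prod_n(1+\zeta\lambda_n)\exp\Big(\sum_{l=1}^{m-1}\frac{(-\zeta\lambda_n)^l}{l}\Big),\qquad\lambda_n=\lambda_n(K_V(z)).
\]
The zeros of $D_\zeta$ in $\Omega$ are exactly the $E_j(\zeta V)$, and their orders are the algebraic multiplicities \cite{LS,F3}. We define
\[
N_V(z)=\sum_n\log_+\big(2s_n(K_V(z))\big),\qquad U_V(z)=\sum_n\log_+|\lambda_n(K_V(z))| .
\]
The function $N_V$ depends only on $W$, and $N_V(\bar z)=N_V(z)$. By Jensen's formula,
\begin{equation}\label{e:U}
U_V(z)=\frac1{2\pi}\int_0^{2\pi}\log|D_{e^{i\theta}}(z)|\dd\theta .
\end{equation}

\subsection{A counting principle}
Let $\alpha>\frac12$. Fix $\eta_0\in(0,1)$ so small that $\sigma=\pi/(2\pi-2\eta)$ is less than $\alpha$ for $0<\eta\le\eta_0$. For such $\eta$ define
\[
\varphi_\eta(re^{i\theta})=r^\alpha\sin(\sigma(\theta-\eta))\quad\text{for }\eta\le\theta\le2\pi-\eta,
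\]
and $\varphi_\eta=0$ elsewhere. Its Laplacian is the positive measure
\begin{equation}\label{e:mu}
\mathrm d\mu_\eta=(\alpha^2-\sigma^2)|z|^{-2}\varphi_\eta\dd A+\sigma|z|^{\alpha-1}\dd s_\eta,
\end{equation}
where $\mathrm ds_\eta$ is arc length on the two rays $\arg z=\pm\eta$.

\begin{proposition}[Counting principle]\label{p:count}
Let $\alpha>\frac12$ and $0<\eta\le\eta_0$. Then
\begin{equation}\label{e:count0}
\sum_j\varphi_\eta(E_j)\le\frac3{2\pi}\int N_V\dd\mu_\eta .
\end{equation}
If $\beta>1$ and $w=w_{\alpha,\beta}$, then
\begin{align}
\sum_jw(E_j)&\lesssim\int_\Omega N_V\,w\,\delta^{-2}\dd A,\label{e:count1}\\
\int_\Omega U_V\,w\,\delta^{-2}\dd A&\lesssim\int_0^{2\pi}\sum_jw\big(E_j(e^{i\theta}V)\big)\dd\theta .\label{e:count2}
\end{align}
\end{proposition}

\begin{proof}
Let $P(\theta)=\sum_{n\in\mathbb Z}2^{-|n|}e^{in\theta}$ be the Poisson kernel, so that $0<P\le3$. Let $\nu$ be the sum of the unit mass at $\zeta=1$ and the measure $(3-P(\theta))\frac{\mathrm d\theta}{2\pi}$ on the circle $\zeta=2e^{i\theta}$. Then $\nu\ge0$ and $\int\zeta^n\dd\nu=0$ for all $n\ge1$. Consequently
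\[
\psi(\lambda)=\int\log|1+\zeta\lambda|\dd\nu(\zeta)
\]
vanishes for $|\lambda|<\frac12$. Also $\psi(\lambda)\le3\log_+|2\lambda|$, since subharmonicity gives
\[
\log|1+\lambda|\le\int_0^{2\pi}\log|1+2e^{i\theta}\lambda|\,P(\theta)\,\frac{\mathrm d\theta}{2\pi}.
\]

Now set
\[
u(z)=\int\log|D_\zeta(z)|\dd\nu(\zeta)=\sum_n\psi\big(\lambda_n(K_V(z))\big).
\]
The exponential factors in $D_\zeta$ drop out because the moments of $\nu$ vanish. The function $u$ is subharmonic in $\Omega$, and $\Delta u$ dominates $2\pi$ times the counting measure of the $E_j$. By Weyl's inequality $u\le3N_V$. Finally, $u=0$ wherever $\|K_V\|<\frac12$.

For $\epsilon>0$ let $\varphi_{\eta,\epsilon}=(1-(\epsilon/|z|)^{\alpha-\sigma})_+\,\varphi_\eta$. Since $|z|^{\sigma-\alpha}\varphi_\eta$ is harmonic in the open sector, we have
\[
\Delta\varphi_{\eta,\epsilon}=\mu_{\eta,\epsilon}+(\alpha-\sigma)\epsilon^{-1}\varphi_\eta\dd s|_{|z|=\epsilon},
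\]
where $0\le\mu_{\eta,\epsilon}\uparrow\mu_\eta$ as $\epsilon\downarrow0$. The supports of $u$ and $\varphi_{\eta,\epsilon}$ meet in a compact subset of $\Omega$. By mollifying $u$ we therefore get
\begin{equation}\label{e:green}
\int\varphi_{\eta,\epsilon}\,\Delta u=\int u\,\Delta\varphi_{\eta,\epsilon}.
\end{equation}
We may assume that the right side of \eqref{e:count0} is finite. The integral of $N_V$ against the circle term is then integrable with respect to $\mathrm d\epsilon/\epsilon$, by \eqref{e:mu}. So it tends to zero along a sequence $\epsilon\to0$, and \eqref{e:count0} follows.

The identity \eqref{e:green} also holds for the subharmonic function $U_V$, and $\Delta U_V$ is given by \eqref{e:U}. Since $U_V\ge0$, we may discard the circle term and obtain
\begin{equation}\label{e:count3}
\int U_V\dd\mu_\eta\le\int_0^{2\pi}\sum_j\varphi_\eta\big(E_j(e^{i\theta}V)\big)\dd\theta .
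\end{equation}
Let $\vartheta\in(0,\pi]$ be the angle between $z$ and the positive axis. Then $\vartheta\sim\delta(z)/|z|$ and $\varphi_\eta\sim|z|^\alpha(\vartheta-\eta)_+$. For $\beta>1$ it follows that
\[
\int_0^{\eta_0}\varphi_\eta\,\eta^{\beta-2}\dd\eta\sim w,\qquad\int_0^{\eta_0}\mu_\eta\,\eta^{\beta-2}\dd\eta\sim w\,\delta^{-2}\dd A .
\]
Integrating \eqref{e:count0} and \eqref{e:count3} in $\eta$ gives \eqref{e:count1} and \eqref{e:count2}.
\end{proof}

\section{Weighted oscillatory integral estimates}\label{s:osc}

\subsection{The short-time part}
The next lemma is \cite[Lemma 3.2]{BLN} with a complex frequency. We repeat the short proof.

\begin{lemma}\label{l:BLN}
For $\kappa\in\R$, $\operatorname{Im}\zeta\ge0$ and $0<a<b<\infty$,
\[
\Big|\kappa\int_a^be^{it\zeta}\,t^{-1+i\kappa}\dd t\Big|\le C(1+|\kappa|)^2 .
\]
\end{lemma}

\begin{proof}
For $\zeta=0$ the left side is at most $2$. Otherwise we rescale so that $|\zeta|=1$. On $t\le1$ we have $|e^{it\zeta}-1|\le t$, which reduces matters to the case $\zeta=0$. On $t\ge1$ we integrate by parts once.
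\end{proof}

Fix a real $\chi\in C_c^\infty([0,\infty))$ with
\[
\chi=1\ \text{ on }[0,1],\qquad\int_0^\infty\chi=0 .
\]
The function $u\mapsto e^u\chi(e^u)$ is then a Schwartz function with integral zero. Hence
\begin{equation}\label{e:mellin}
s\chi(s)=\int_\R c(\kappa)s^{i\kappa}\dd\kappa\quad(s>0),\qquad c\in\mathcal S(\R),\quad c(0)=0 .
\end{equation}
For $\varrho,T>0$ and $z$ in the upper half-plane $\C_+$, define
\[
F_{\varrho,T}(z)=\int_0^\infty\big(1-\chi(t/T)\big)\,t^{-d/2}\,e^{i(\varrho^2/(4t)+tz)}\dd t .
\]

\begin{proposition}\label{p:split}
There is a constant $\epsilon>0$ with the following property. If $W$ is a simple function whose support has finite measure and $z\in\C_+$, then
\[
N_V(z)\lesssim\iint|V(x)||V(x')|\,|F_{\varrho,T}(z)|^2\dd x\dd x',
\]
where $\varrho=|x-x'|$ and $T=\epsilon/(W(x)W(x'))$.
\end{proposition}

\begin{proof}
Write $W=\sum_aW_a\one_{A_a}$ with $W_a>0$ and the $A_a$ disjoint, and let $T_{ab}=\epsilon/(W_aW_b)$. Using $R(z)=i\int_0^\infty e^{it(z+\Delta)}\dd t$, we split $WR(z)W=K_0+K_1$, where
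\[
K_0=i\sum_{a,b}W_aW_b\,\one_{A_a}\Big(\int_0^\infty\chi(t/T_{ab})\,e^{it(z+\Delta)}\dd t\Big)\one_{A_b}.
\]
By \eqref{e:mellin},
\[
W_aW_b\,\chi(t/T_{ab})=\epsilon\int c(\kappa)\,\epsilon^{-i\kappa}\,W_a^{i\kappa}W_b^{i\kappa}\,t^{-1+i\kappa}\dd\kappa .
\]
Thus $K_0$ is the norm limit, as $n\to\infty$, of
\[
i\epsilon\int c(\kappa)\,\epsilon^{-i\kappa}\,W^{i\kappa}m_{\kappa,n}(D)W^{i\kappa}\dd\kappa,\qquad m_{\kappa,n}(\xi)=\int_{1/n}^ne^{it(z-|\xi|^2)}t^{-1+i\kappa}\dd t .
\]
Here $W^{i\kappa}$ is set to zero where $W=0$. Lemma \ref{l:BLN} gives
\[
\|K_0\|\le C\epsilon\int\frac{|c(\kappa)|}{|\kappa|}(1+|\kappa|)^2\dd\kappa .
\]
The integral is finite because $c(0)=0$. We fix $\epsilon$ so that $\|K_0\|\le\frac14$. Then
\[
N_V(z)\le\sum_n\log_+\big(\tfrac12+2s_n(K_1)\big)\lesssim\|K_1\|_{\mathcal C^2}^2 .
\]
The kernel of $e^{it\Delta}$ is $(4\pi it)^{-d/2}e^{i\varrho^2/(4t)}$. So the kernel of $K_1$ is a constant multiple of $W(x)W(x')F_{\varrho,T}(z)$, which completes the proof.
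\end{proof}

\subsection{The long-time part}
We call a positive measure $\mu$ on $\C\setminus\R$ a \emph{Carleson measure} if it gives mass $O(\ell)$ to every disc of radius $\ell$ centred on $\R$. Carleson's theorem \cite{Garnett} states that, for such $\mu$,
\[
\int_{\C_+}|f|^2\dd\mu\lesssim\int_\R|f|^2\qquad\text{for all }f\in H^2(\C_+).
\]

\begin{proposition}\label{p:far}
\begin{enumerate}
\item[$(i)$] If $d\ge1$ and $\gamma>\frac12$, then
\[
\int_{\C_+}|F_{\varrho,T}(z)|^2(\operatorname{Im}z)^{2\gamma-2}\dd A\lesssim T^{2-d-2\gamma}.
\]
\item[$(ii)$] If $d\ge2$, $\frac12<\alpha\le1$ and $\mu$ is a Carleson measure, then
\[
\int_{\C_+}|F_{\varrho,T}(z)|^2|z|^{\alpha-1}\dd\mu\lesssim\varrho^{2\alpha-2}\,T^{3-d-2\alpha}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Plancherel's theorem in $\operatorname{Re}z$, the integral in $(i)$ is at most a constant times
\[
\int_0^\infty\!\!\int_T^\infty t^{-d}e^{-2yt}y^{2\gamma-2}\dd t\dd y\sim\int_T^\infty t^{1-d-2\gamma}\dd t\sim T^{2-d-2\gamma}.
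\]

For $(ii)$, write $F=F_{\varrho,T}$ and note that $F\in H^2(\C_+)$ since $d\ge2$. Apply Carleson's theorem to $(z+iy)^{(\alpha-1)/2}F(z)$ and let $y\downarrow0$. It then remains to bound $\int_\R|F(\lambda)|^2|\lambda|^{\alpha-1}\dd\lambda$.

For $\tau=2^jT$, $j\ge0$, let $F_\tau$ be the contribution of $t\in[\tau,2\tau]$, and put $\Gamma=\varrho^2/(32\tau^2)$. Plancherel's theorem gives
\[
\int_{|\lambda|>\Gamma}|F_\tau(\lambda)|^2|\lambda|^{\alpha-1}\dd\lambda\lesssim\Gamma^{\alpha-1}\tau^{1-d}.
\]
If $|\lambda|\le\Gamma$, the derivative of the phase $\varrho^2/(4t)+t\lambda$ is monotone and has modulus at least $\Gamma$. By van der Corput's lemma and the trivial bound,
\[
|F_\tau(\lambda)|^2\lesssim\tau^{-d}\min\{\tau,\Gamma^{-1}\}^2\le\tau^{1-d}\Gamma^{-1}.
\]
So the range $|\lambda|\le\Gamma$ also contributes $O(\Gamma^{\alpha-1}\tau^{1-d})$. Thus the weighted $L^2$ norm of $F_\tau$ is $O(\varrho^{\alpha-1}\tau^{(3-d-2\alpha)/2})$. These norms form a convergent geometric series, since $d+2\alpha>3$.
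\end{proof}

\section{Eigenvalue sums: the critical case}\label{s:critical}

We first need a pointwise bound, which comes from cutting $V$ at height $\delta(z)$ as in \cite{LT}. Fix $s$ with $\max\{1,\frac d2\}<s<q$, and set
\[
\omega(t)=t^{q-s}\int_{|V|>t/64}|V|^s\dd x .
\]
We have $\omega(t')\lesssim\omega(t)$ for $t\le t'\le2t$. Summing a geometric series gives
\begin{equation}\label{e:omega}
\sum_{t\in2^{\mathbb Z}}\omega(t)\lesssim M(V).
\end{equation}

\begin{lemma}\label{l:local}
Let $G(z)=|z|^{d/2-1}\delta(z)^{1-q}\,\omega(\delta(z))$. Then $N_V\lesssim\min\{G,G^2\}$ on $\Omega$.
\end{lemma}

\begin{proof}
Let $g(\xi)=||\xi|^2-z|^{-1/2}$ and $X=g(D)W$. Then $WR(z)W=X^*\Theta X$ with $\Theta$ unitary. Let $X_1=g(D)W\one_{\{|V|>\delta(z)/64\}}$. Since $\|g\|_\infty=\delta(z)^{-1/2}$, we have $\|X-X_1\|\le\frac18$. Therefore
\[
s_{2n}(K_V(z))\le s_{2n-1}(K_V(z))\le\big(s_n(X_1)+\tfrac18\big)^2 .
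\]
Only those $n$ with $s_n(X_1)>\frac12$ contribute to $N_V(z)$. Hence $N_V(z)\lesssim\|X_1\|_{\mathcal C^{2s}}^{2s}$, and $N_V(z)=0$ if $\|X_1\|_{\mathcal C^{2s}}\le\frac12$. The Kato--Seiler--Simon inequality and \eqref{e:symbol} give $\|X_1\|_{\mathcal C^{2s}}^{2s}\lesssim G(z)$, and both bounds follow.
\end{proof}

\begin{proposition}\label{p:critical}
\begin{enumerate}
\item[$(i)$] If $d\ge1$ and $\gamma>\frac12$, then
\[
\int_\Omega N_V\,\delta^{2\gamma-2}\dd A\lesssim M(V)^2 .
\]
\item[$(ii)$] If $d\ge2$, $\frac d{4d-2}<\gamma\le\frac12$ and $\mu$ is a Carleson measure, then
\[
\int N_V\,|z|^{\alpha_*-1}\dd\mu\lesssim M(V)^{\alpha_*/\gamma}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
If $W_n\uparrow W$, then $W_nR(z)W_n\to WR(z)W$ in norm for each $z\in\Omega$. By Fatou's lemma we may therefore assume that $W$ is simple. By symmetry it suffices to integrate over $\C_+$.

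We begin with $(i)$. Where $\operatorname{Re}z>0$ we have $\delta(z)=\operatorname{Im}z$. By Propositions \ref{p:split} and \ref{p:far}$(i)$, this region contributes at most a constant times
\[
\iint\big(|V(x)||V(x')|\big)^{1+\frac{d+2\gamma-2}2}\dd x\dd x'=M(V)^2 .
\]
Where $\operatorname{Re}z\le0$ we have $\delta(z)=|z|$, and Lemma \ref{l:local} gives $N_V\lesssim|z|^{-2\gamma}\omega(|z|)^2$. By \eqref{e:omega} this region also contributes $O(M(V)^2)$.

For $(ii)$, note that $\frac12<\alpha_*\le1$. Propositions \ref{p:split} and \ref{p:far}$(ii)$ bound the integral by a constant times
\[
\iint\frac{|V(x)|^p|V(x')|^p}{|x-x'|^{2-2\alpha_*}}\dd x\dd x',\qquad p=\alpha_*+\frac{d-1}2 .
\]
This is $O(\||V|^p\|_r^2)$ with $r=d/(d-1+\alpha_*)$. Here we use the Hardy--Littlewood--Sobolev inequality if $\alpha_*<1$, and the bound is trivial if $\alpha_*=1$. The definition of $\alpha_*$ gives $r=\frac{d-2\gamma}{d-1}$. Hence $pr=q$ and $2/r=\alpha_*/\gamma$, as required.
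\end{proof}

\begin{proof}[Proof of Theorems \ref{t:large} and \ref{t:small} at the critical pair]
For $\gamma>\frac12$, the estimate \eqref{e:critical} follows from \eqref{e:count1} with $\alpha=\beta=2\gamma$ and Proposition \ref{p:critical}$(i)$.

For $\gamma\le\frac12$, we use \eqref{e:count0} with $\alpha=\alpha_*$. By \eqref{e:mu},
\[
|z|^{1-\alpha_*}\dd\mu_\eta\lesssim|z|^{-1}\dd A+\mathrm ds_\eta ,
\]
and the right side is a Carleson measure uniformly in $\eta$. Proposition \ref{p:critical}$(ii)$ therefore gives $\sum_j\varphi_\eta(E_j)\lesssim M(V)^{\alpha_*/\gamma}$. As $\eta\to0$ we have $\varphi_\eta(re^{i\theta})\to r^{\alpha_*}\sin\frac\theta2$, which is comparable to $w_{\alpha_*,1}$. Fatou's lemma finishes the proof.
\end{proof}

\section{Eigenvalue sums: the non-critical case}\label{s:noncritical}

By scaling we assume $M(V)=1$ in this section. We set
\[
a=w_{\gamma,q}=|z|^{-d/2}\delta^q,\qquad b=w_{\alpha_*,\beta_*},\qquad\mathrm d\mathfrak m=N_V\,\delta^{-2}\dd A .
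\]

\begin{lemma}\label{l:sum}
Let $\rho(z)=|z|^c\delta(z)^{c'}$ with $c,c'\in\R$ and $c\ne0$. Then
\[
\int_{\{\rho\le1\}}\rho\,a\dd\mathfrak m\le C_{c,c'} .
\]
\end{lemma}

\begin{proof}
Lemma \ref{l:local} gives $a\dd\mathfrak m\lesssim\omega(\delta)(|z|\delta)^{-1}\dd A$. For dyadic $r$ and $t$, the set $\{r\le|z|<2r,\ t\le\delta<2t\}$ has area $O(rt)$. So its measure under $a\dd\mathfrak m$ is $O(\omega(t))$. For fixed $t$, the numbers $r^ct^{c'}$ which are $O(1)$ have sum $O(1)$, because $c\ne0$. We conclude by \eqref{e:omega}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:large} and \ref{t:small} (sufficiency part)]
Both $(\gamma,q)$ and $(\alpha_*,\beta_*)$ lie on the line $\beta=L_d(\alpha)$. Also
\[
L_d(\alpha)-L_1(\alpha)=(d-1)\Big(1-\frac\alpha{2\gamma}\Big).
\]
By monotonicity in $\beta$ and the previous section, three cases remain.

\smallskip
\emph{Case $\mathbf A$: $\alpha=\gamma>\frac12$ and $\beta>q$.} Here $w_{\alpha,\beta}=\rho a$ with $\rho=(\delta/|z|)^{\beta-q}\le1$. The estimate follows from \eqref{e:count1} and Lemma \ref{l:sum}.

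\smallskip
\emph{Case $\mathbf B$: $\max\{\gamma,\frac12\}<\alpha<\alpha_*$ and $\beta=L_d(\alpha)$.} Here $\beta>1$, and $w_{\alpha,\beta}=a^{1-\theta}b^\theta$ for some $\theta\in(0,1)$. By \eqref{e:count1} we must bound $\int a^{1-\theta}b^\theta\dd\mathfrak m$.

On $\{b\le a\}$ we apply Lemma \ref{l:sum} with $\rho=(b/a)^\theta$. The exponent of $|z|$ in $\rho$ is $\theta(\alpha_*-\beta_*+\frac d2)$, which is positive.

On $\{a<b\}$ the integrand is at most $b$. For $\gamma>\frac12$ we can then use Proposition \ref{p:critical}$(i)$. For $\gamma\le\frac12$, the integral over $\{a<b\}$ equals $\int N_V|z|^{\alpha_*-1}\dd\mu$, where
\[
\mathrm d\mu=H\,\delta^{-1}\dd A,\qquad H=(a/b)^{1-\theta}\one_{\{a<b\}} .
\]
By Proposition \ref{p:critical}$(ii)$ it suffices to check that $\mu$ is a Carleson measure. Write $z=x+iy$. In the region $|y|\le x$ we have $\delta=|y|$ and $a/b\sim x^{1-\alpha_*-d/2}|y|^{q-1}$. Since $q>1$, it follows that $\int_{-x}^xH\,|y|^{-1}\dd y\lesssim1$ uniformly in $x$. Outside this region $\mathrm d\mu\lesssim|z|^{-1}\dd A$. Both parts are therefore Carleson measures.

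\smallskip
\emph{Case $\mathbf C$: $\alpha>\alpha_*$.} If $\gamma>\frac12$ and $\beta=L_1(\alpha)$, then
\[
w_{\alpha,\beta}=\delta^{2\gamma}\big(\delta^{\gamma-1/2}|z|^{1/2}\big)^{(\alpha-2\gamma)/\gamma},
\]
and we combine \eqref{e:critical} with \eqref{e:single2}. If $\gamma\le\frac12$ and $\beta=1$, then $w_{\alpha,1}=|z|^{\alpha-\alpha_*}b$, and we combine the critical estimate with \eqref{e:single1}.
\end{proof}

\section{Necessary conditions}\label{s:nec}

\begin{proposition}\label{p:nec}
Suppose that \eqref{e:main} holds for all bounded compactly supported $V$. Then $\alpha\ge\gamma$. If in addition $\alpha>\frac12$ and $\beta>1$, then $\beta\ge L_1(\alpha)$ and $\beta\ge L_d(\alpha)$.
\end{proposition}

This gives the necessity parts of both theorems. Indeed, if \eqref{e:main} holds for $(\alpha,\beta)$, then it holds for $(\alpha,\beta')$ whenever $\beta'>\beta$. For $\alpha>\frac12$ we deduce
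\[
\max\{\beta,1\}\ge\max\{L_1(\alpha),L_d(\alpha)\}.
\]
When $\gamma>\frac12$ we have $\alpha\ge\gamma>\frac12$ and $L_1(\alpha)>1$, so $\max\{\beta,1\}=\beta$. The exceptional pair is excluded by Theorem \ref{t:known}$(ii)$.

The condition $\beta\ge L_1(\alpha)$ comes from a tube, as in \cite{BC}. The condition $\beta\ge L_d(\alpha)$ reflects the radial example of \cite{BPS}. We do not locate any eigenvalues. Instead we use \eqref{e:count2}, Gaussian quasimodes in the spirit of Davies \cite{Davies}, and a random perturbation. Related uses of plurisubharmonicity and of random perturbations appear in \cite{Ch,Sj}.

In the next lemma, $H_0$ is either $-\Delta$ on $L^2(\R^d)$ or its restriction to the functions with a fixed real spherical harmonic as angular part. In the second case all potentials and the set $B$ are radial. We write $U_V^{H_0}$ for the function $U_V$ formed with $H_0$. The first part of the lemma is a variant of an argument in \cite{BC}.

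\begin{lemma}\label{l:quasi}
Let $B$ be compact, and let $V_1,\dots,V_J$ be bounded and supported in $B$. Let $V=\sum_jc_jV_j$ with $|c_j|\le1$, and let $z\in\Omega$. Suppose that
\[
\|(H_0+V-z)\psi\|_2\le\epsilon\|\psi\|_2
\]
for some $\psi\ne0$ supported in $B$. Then there is a potential $Y$ with $|Y|\le\epsilon\one_B$ such that $z$ is an eigenvalue of $H_0+V+Y$. Moreover, for any bounded $Y_1,\dots,Y_n$ supported in $B$, the random potential
\[
\mathbf V=4\Big(\sum_j\xi_jV_j+\xi Y+\sum_l\xi_l'Y_l\Big)
\]
satisfies $\E\,U^{H_0}_{\mathbf V}(z)\ge3^{-J-1}\log2$. Here $\xi_j,\xi,\xi'_l$ are independent and uniformly distributed on the unit circle.
\end{lemma}

\begin{proof}
If $z$ is an eigenvalue of $H_0+V$, take $Y=0$. Otherwise $S=\one_B(H_0+V-z)^{-1}\one_B$ is compact, and $\varsigma=\|S\|\ge\epsilon^{-1}$. Since $H_0$ is real and self-adjoint, the antilinear operator $Af=S\bar f$ satisfies $A^2=SS^*$. Choose $f_0\ne0$ with $A^2f_0=\varsigma^2f_0$. Put $f=Af_0+\varsigma f_0$, or $f=if_0$ if this vanishes. In either case $S\bar f=\varsigma f$.

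Let $Y=-\varsigma^{-1}\bar f/f$ where $f\ne0$, and $Y=0$ elsewhere. Then $SYf=-f$. The function $v=(H_0+V-z)^{-1}Yf$ therefore equals $-f$ on $B$, and $(H_0+V+Y-z)v=0$. This proves the first claim.

It follows that $-1$ is an eigenvalue of the Birman--Schwinger operator of $V+Y$. Hence $U^{H_0}_{2(V+Y)}(z)\ge\log2$. For a potential $V'$ supported in $B$, the Birman--Schwinger operator has the same non-zero eigenvalues as $V'\one_B(H_0-z)^{-1}\one_B$. By \eqref{e:U}, $U^{H_0}_{V'}(z)$ is thus a non-negative plurisubharmonic function of the coefficients of $V'$ in the span of $V_j,Y,Y_l$.

We apply the Poisson inequality on the polydisc of radius $4$, at the point corresponding to $2(V+Y)$. The Poisson kernel is at most $3$ in each of the first $J+1$ variables, and it equals $1$ in the others. This gives the second claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:nec}]
Take $n$ disjoint translates of a fixed deep real well. By the min-max principle there are at least $n$ negative eigenvalues of size $\sim1$, while $M(V)\sim n$. Hence $\alpha\ge\gamma$.

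Now let $\alpha>\frac12$ and $\beta>1$. Let $h>0$ be small and $\Lambda=\log(1/h)$. We write $\lessapprox$ for an inequality which holds up to a fixed power of $\Lambda$. Put
\[
Z=\{k^2+ih:\ k>0,\ k^2\in[1,2]\cap h\mathbb Z\}.
\]
The open discs of radius $h/2$ centred at the points of $Z$ are disjoint. On them $w_{\alpha,\beta}\delta^{-2}\sim h^{\beta-2}$. The sub-mean value inequality, \eqref{e:count2} and \eqref{e:main} therefore give
\begin{equation}\label{e:test}
h^\beta\sum_{z\in Z}U_V(z)\lesssim M(V)^{\alpha/\gamma}
\end{equation}
for every bounded compactly supported $V$.

\smallskip
\emph{The tube.} Write $x=(x_1,x')$ and let
\[
B=\{|x_1|\le\Lambda h^{-1},\ |x'|\le\Lambda h^{-1/2}\}.
\]
For $z=k^2+ih\in Z$, consider $\psi_z=\exp(ikx_1-\frac12h^2x_1^2-\frac12h|x'|^2)$. It solves $(-\Delta+V_z-z)\psi_z=0$ with
\[
V_z=ih-(d-1)h-h^2-2ikh^2x_1+h^4x_1^2+h^2|x'|^2 .
\]
Let $V_1,\dots,V_4$ be the functions $h$, $h^2x_1$, $h^4x_1^2$, $h^2|x'|^2$, each multiplied by $(d+3)\one_B$. Then $|V_j|\lessapprox h$, and $V_z\one_B=\sum_jc_jV_j$ with $|c_j|\le1$.

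We have $|\psi_z|\le e^{-\Lambda^2/8}$ outside $\frac12B$. So a smooth truncation of $\psi_z$ to $B$ satisfies the hypothesis of Lemma \ref{l:quasi} with $\epsilon=h^2$. Let $Y_z$ be the resulting potential, and set
\[
\mathbf V=4\sum_j\xi_jV_j+4\sum_{z\in Z}\xi_zY_z .
\]
Then $\E\,U_{\mathbf V}(z)\gtrsim1$ for every $z\in Z$. Since $\#Z\sim h^{-1}$, we have $|\mathbf V|\lessapprox h\one_B$, and hence $M(\mathbf V)\lessapprox h^{\gamma-1/2}$. Taking expectations in \eqref{e:test} gives
\[
h^{\beta-1}\lessapprox h^{(\gamma-1/2)\alpha/\gamma}.
\]
Letting $h\to0$, we obtain $\beta\ge L_1(\alpha)$.

\smallskip
\emph{The shell.} We may assume $d\ge2$. Let
\[
r_0=2\Lambda/h,\qquad B=\{||x|-r_0|\le\Lambda/h\},\qquad V_1=\big(ih-2ih^2(|x|-r_0)\big)\one_B .
\]
For a spherical harmonic of degree $\ell$, the Laplacian reduces to
\[
H_\ell=-\partial_r^2+m_\ell r^{-2}\ \text{ on }L^2(0,\infty),\qquad m_\ell=\big(\ell+\tfrac{d-2}2\big)^2-\tfrac14 .
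\]
For radial $V$ we have $U_V=\sum_\ell d_\ell U_V^{H_\ell}$, where the multiplicities satisfy $\sum_{\ell\le1/h}d_\ell\sim h^{1-d}$.

Fix $\ell\le1/h$ and $z=k^2+ih\in Z$. For $|r-r_0|\le\Lambda/h$ define, with principal branches,
\[
p=\big(k^2-m_\ell r^{-2}+2ih^2(r-r_0)\big)^{1/2},\qquad\psi=p^{-1/2}\exp\Big(i\int_{r_0}^rp\Big).
\]
On this interval $|m_\ell|r^{-2}\le\frac12$. Thus $|p|\sim\operatorname{Re}p\sim1$, $p'=O(h)$ and $p''=O(h^2)$. Consequently
\[
(H_\ell+V_1-z)\psi=-p^{1/2}(p^{-1/2})''\,\psi=O(h^2)\psi .
\]
Also $\operatorname{Im}p=h^2(r-r_0)/\operatorname{Re}p$. So $|\psi|\sim1$ for $|r-r_0|\le1/h$, while $|\psi|+|\psi'|\lesssim e^{-c\Lambda^2}$ for $|r-r_0|\ge\Lambda/(2h)$.

After a smooth truncation, Lemma \ref{l:quasi} applies with $\epsilon=O(h^2)$. It provides radial potentials $Y_{z,\ell}$, and we set
\[
\mathbf V=4\xi_1V_1+4\sum_{z\in Z}\sum_{\ell\le1/h}\xi_{z,\ell}Y_{z,\ell} .
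\]
Then $\E\,U_{\mathbf V}(z)\gtrsim h^{1-d}$ for every $z\in Z$. The double sum has $O(h^{-2})$ terms, each of size $O(h^2)$. By Khintchine's inequality, $\E|\mathbf V(x)|^t\lessapprox h^t$ for each fixed $t>0$. Since $\alpha\ge\gamma$ and $|B|\lessapprox h^{-d}$, Minkowski's inequality gives
\[
\E\,M(\mathbf V)^{\alpha/\gamma}\lessapprox h^{(q-d)\alpha/\gamma}.
\]
Now \eqref{e:test} yields $h^{\beta-d}\lessapprox h^{(q-d)\alpha/\gamma}$. Letting $h\to0$, we obtain $\beta\ge L_d(\alpha)$.
\end{proof}

\section{Applications}\label{s:app}

\subsection{Accumulation at the essential spectrum}
Let $\gamma>\frac12$, or $\gamma=\frac12$ and $d\ge2$. For every $V\in L^{\gamma+d/2}$, the whole sequence $(\delta(E_j))_j$ belongs to $\ell^{2\gamma}$, and
\[
\#\{j:\delta(E_j)\ge t\}\lesssim t^{-2\gamma}M(V)^2\qquad(t>0).
\]
This holds with no restriction on the real parts of the eigenvalues.

\subsection{Eigenvalues outside a cone}
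Let $\gamma>\frac12$, $\varepsilon>0$ and $0<\tau\le1$. Theorem \ref{t:large} with $(\alpha,\beta)=(\gamma,\gamma+\frac d2+\varepsilon)$ gives
\[
\sum_{\delta(E_j)\ge\tau|E_j|}|E_j|^\gamma\le C_{d,\gamma,\varepsilon}\,\tau^{-\gamma-d/2-\varepsilon}\int_{\R^d}|V|^{\gamma+d/2}.
\]
Thus a bound of the type proved in \cite{FLLS} for $\gamma\ge1$ holds for all $\gamma>\frac12$.

\end{document}
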